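\documentclass[10pt]{amsart}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Griff}{\mathrm{Griff}}
\newcommand{\im}{\mathrm{Im}\,}
\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\OO}{\mathcal O}

\title{Lines and integral Chow groups of cubic hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a cubic hypersurface of dimension $n\geq 4$ containing a line, over any field and with any singularities, and let $F(X)$ be its scheme of lines. We prove that the universal line induces a surjection $\CH_{i-1}(F(X))\to \CH_i(X)$ for all $1\leq i\leq n-1$. This range is optimal. Mboro had obtained the surjectivity for smooth cubics under several hypotheses, among them $n\geq 2^i+1$. We then show that such an exponential bound cannot be avoided in the question of the triviality of $\CH_i(X)$. Every smooth complex cubic of dimension $n\geq 2^i+14$ has $\CH_i(X)\simeq\ZZ$. On the other hand, for $n$ large and $(1+\varepsilon)\log_2 n\leq i\leq(\frac12-\varepsilon)n$, some smooth complex cubic $n$-fold has a nonzero Griffiths group of $i$-cycles.
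\end{abstract}
\maketitle

\section*{Introduction}

Let $X\subset\PP^{n+1}_k$ be a cubic hypersurface over a field $k$. We write $H$ for the hyperplane class and $H_X^c=H^c\cap[X]$. Let $F_r(X)$ be the scheme of $r$-planes in $X$, and let $p_r:P_r\to F_r(X)$, $q_r:P_r\to X$ be the projections of the universal $r$-plane. They define the cylinder maps
$$P_{r*}=q_{r*}p_r^*:\CH_{i-r}(F_r(X))\to\CH_i(X).$$
For $r=1$ we omit the index.

With rational coefficients, these maps are the main tool for computing the Chow groups of small dimension of a smooth complex cubic. The results of Esnault--Levine--Viehweg \cite{ELV}, improved by Otwinowska \cite{Ot}, give $\CH_i(X)_{\mathbb Q}\simeq\mathbb Q$ for $i$ up to about $\sqrt{6n}$. The expected range is $n\geq 3i+2$ \cite[Conjecture 1.9]{Pa}.

Less is known with integral coefficients. Paranjape \cite[Theorem 0.3]{Pa} proved that $\CH_i(X)\simeq\ZZ$ when $n$ is large enough with respect to $i$. Shen \cite{Sh1}, \cite{Sh2} proved that $\CH_1$ of a smooth cubic of dimension at least $3$ containing a line is generated by lines, over any field. Colliot-Th\'el\`ene \cite{CT} treated $1$-cycles on singular complex cubics. In higher dimension, after work of Pan \cite{Pan} on $2$-cycles, Mboro \cite{Mb} obtained the surjectivity of $P_*$ onto $\CH_i(X)$ for $n\geq 2^i+1$. He assumes that $X$ is smooth and contains a $\PP^i$, that $k$ is algebraically closed of characteristic $\neq2$, and that resolution of singularities holds in dimension $\leq i$. He deduced that $\CH_2(X)\simeq\ZZ$ for $n\geq9$ in characteristic $0$. The $2$-cycles of cubic fivefolds were then described by Fu and Tian \cite{FT}.

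In the first section we remove all these assumptions.

\begin{theorem}\label{thmA}
Let $X\subset\PP^{n+1}_k$ be a cubic hypersurface over an arbitrary field, possibly singular, reducible or nonreduced. Assume that $X$ contains a line defined over $k$.

(i) For $1\leq i\leq n$, we have $\CH_i(X)=P_*\CH_{i-1}(F(X))+\ZZ\cdot H_X^{n-i}$.

(ii) For $1\leq i\leq n-1$ and $(n,i)\neq(3,2)$, the map $P_*:\CH_{i-1}(F(X))\to\CH_i(X)$ is surjective.
\end{theorem}

The line always exists if $k$ is algebraically closed and $n\geq2$. Statement (ii) is false for $i=n$, for $(n,i)=(3,2)$, and without the line (Remark \ref{sharp}).

\begin{remark}
The proof uses secant lines, and the odd coefficient $2e-3$ which occurs in it comes from Shen's formula for curves \cite{Sh1}. Mboro extended that formula to smooth subvarieties. For smooth $X$ in characteristic $0$ and $2i<n$, one could also reach (i) by combining his extension with the smoothing theorem of Koll\'ar and Voisin \cite{KV}. We instead fibre an arbitrary subvariety in curves and compute a single multiplicity at its generic point, so that singularities play no role.
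\end{remark}

The bound $2^i+1$ comes from the Tsen--Lang theorem. In view of Theorem \ref{thmA}, one may hope to eliminate exponential bounds altogether, passing from lines to $i$-planes and obtaining $\CH_i(X)\simeq\ZZ$ in the range known with rational coefficients. Our second result, proved in the last section, shows that this is impossible. We denote by $\Griff_i(X)$ the group of homologically trivial $i$-cycles modulo algebraic equivalence.

\begin{theorem}\label{thmB}
Let $\varepsilon>0$. For all sufficiently large $n$ and all $i$ with
$$(1+\varepsilon)\log_2n\leq i\leq(\tfrac12-\varepsilon)n,$$
there is a smooth cubic hypersurface $X\subset\PP^{n+1}_{\CC}$ such that $\Griff_i(X)\neq0$ and such that $\CH_i(X)$ is not generated by $H_X^{n-i}$ and the $i$-planes of $X$. If moreover $n\geq 2i+(i+2)(2i+3)/3$, then $\Griff_i(X)$ contains an element of order $2$.
\end{theorem}

The method also gives a smooth cubic of dimension $25$ with $\Griff_7(X)\neq0$ (Example \ref{ex25}). This example already lies in the range $n\geq3i+2$.

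The logarithmic bound is asymptotically optimal. This follows from the next statement, which we obtain in the second section by combining the methods of Mboro and Paranjape.

\begin{proposition}\label{propC}
Let $X$ be a smooth cubic hypersurface of dimension $n\geq2^i+14$ over an algebraically closed field of characteristic $\neq2$. Then $\CH_i(X)\simeq\ZZ$, generated by an $i$-plane.
\end{proposition}

\begin{corollary}
Let $\iota(n)$ be the smallest $i$ for which some smooth complex cubic $n$-fold has $\CH_i(X)\not\simeq\ZZ$. Then $\iota(n)/\log_2n\to1$ as $n\to\infty$.
\end{corollary}

We do not determine $\iota(n)$ exactly. The cubics of Theorem \ref{thmB} are special, and we prove nothing about the conjecture with rational coefficients.

The proof of Theorem \ref{thmB} degenerates an open subset of $X$ to a family of quadric cones whose anisotropic part is a subform of a Pfister form. The use of such forms in degenerations of hypersurfaces is due to Schreieder \cite{Sch}, in his work on the rationality problem. That problem has since been settled for very general hypersurfaces of degree $\geq4$ in \cite{Ho}, \cite{BBPZ}. See also \cite{RC} for a recent use of degenerations in the study of Griffiths groups of rationally connected varieties. The difficulty here is to produce a form of exponentially large rank from an equation of degree $3$.

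Varieties are integral, and we follow \cite{Fu} for intersection theory.

\section{Secant lines}

In this section $X=\{f=0\}\subset\PP^{n+1}=P(V)$ contains a line $l_0$, and $1\leq i\leq n$. Projective bundles parametrize lines. We put
$$R_i=P_*\CH_{i-1}(F(X))+\ZZ\cdot H_X^{n-i}\subset\CH_i(X).$$
Note that $X\cdot\xi\in\ZZ\cdot H_X^{n-i}$ for every $\xi\in\CH_{i+1}(\PP^{n+1})$.

Let $T$ be a projective scheme mapping to the Grassmannian $G=G(2,V)$. We denote by $S$ the tautological subbundle on $T$, and by $p:P_T=P(S)\to T$ and $q:P_T\to\PP^{n+1}$ the projections. We omit pull-backs of divisor classes from the notation. Put $g=c_1(S^\vee)$ and $\zeta=g-H$, so that $H$ and $\zeta$ are the Chern roots of $p^*S^\vee$. A section of $p$ given by $y:T\to\PP^{n+1}$ is the zero locus of $\OO(-1)\to S/y^*\OO(-1)$. Its class is therefore
\begin{equation}\label{section}
H-g+y^*H.
\end{equation}

\subsection{The residual formula}

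The first lemma adapts the use of a nodal hyperplane section in \cite{Mb}.

\begin{lemma}\label{hyp}
We have $H\cdot\CH_{i+1}(X)\subset R_i$. If $T\to G$ factors through $F(X)$, then $q_*\CH_i(P_T)\subset R_i$.
\end{lemma}

\begin{proof}
The second assertion follows from the first and the projective bundle formula. For the first we may assume $i<n$.

Let $o\in X(k)$. Choose a hyperplane $\Pi\ni o$, equal to the tangent hyperplane if $X$ is smooth at $o$. In coordinates on $\Pi$ with $o=[1:0:\dots:0]$, we have $f_{|\Pi}=x_0Q+C$, where $Q,C$ are forms in $x_1,\dots,x_n$. Every class in $H\cdot\CH_{i+1}(X)$ comes from $Y=X\cap\Pi$, so it suffices to show that $\CH_i(Y)$ maps to $R_i$.

The subscheme $Y_0=\{Q=C=0\}\subset\Pi$ is a cone, and $Y_0\setminus\{o\}$ is a line bundle over its base. As $i\geq1$, the group $\CH_i(Y_0)$ is generated by cones with vertex $o$, whose classes lie in $\im P_*$. If $Q=0$, then $Y=Y_0$ and we are done.

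Otherwise, projection from $o$ identifies $Y\setminus Y_0$ with $\PP^{n-1}\setminus\{Q=0\}$. Hence $\CH_i(Y\setminus Y_0)$ is generated by the restriction of $H^{n-1-i}\cap[Y]$. The image of this last class in $\CH_i(X)$ is $H_X^{n-i}$, and we conclude by the localization sequence.
\end{proof}

Let $X^{[2]}$ be the Hilbert scheme of length $2$ subschemes of $X$. It maps to $G$, since such a subscheme spans a line. Let $T$ be a projective scheme of pure dimension $i+1$ with a morphism to $X^{[2]}$. The corresponding family of subschemes is a relative Cartier divisor $D\subset P_T$ of degree $2$. Thus $\OO(2)(-D)=p^*\mathcal A$ for a line bundle $\mathcal A$ on $T$. Put $a=c_1(\mathcal A)$.

\begin{proposition}\label{residual}
The class $q_*((g+a)\cap[D])\in\CH_i(X)$ belongs to $R_i$.
\end{proposition}

\begin{proof}
As $q^*f$ vanishes on $D$, it is the product of the equation of $D$ and a section
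$$\rho\in H^0(P_T,\OO(1)\otimes p^*\mathcal A)=H^0(T,S^\vee\otimes\mathcal A).$$
Let $W\subset P_T$ and $E\subset T$ be the zero schemes of $\rho$ in these two interpretations. Then $q(W)\subset X$, and $E$ maps to $F(X)$.

Let $\omega\in\CH_{i+1}(W)$ be the intersection of $[P_T]$ with the pseudo-divisor defined by $\rho$. It is defined even if $\rho=0$. By additivity and the projection formula \cite[Proposition 2.3]{Fu},
$$q_*((g+a)\cap[D])+q_*((g+a)\cap\omega)=X\cdot q_*((g+a)\cap[P_T])\in R_i.$$
On $W$, the section $\rho$ takes values in the kernel of $p^*(S^\vee\otimes\mathcal A)\to\OO(1)\otimes p^*\mathcal A$. This kernel is a line bundle of class $\zeta+a$, and the zero scheme of $\rho$ in it is $P_E$. So $(\zeta+a)\cap\omega$ comes from $\CH_i(P_E)$. Since $g+a=H+(\zeta+a)$, Lemma \ref{hyp} gives $q_*((g+a)\cap\omega)\in R_i$.
\end{proof}

We shall need the degree of $g+a$ on certain curves. Let $C$ be a projective curve over an extension $K$ of $k$, with a morphism $C\to T$. Suppose that the pull-back of $D$ is the sum of a constant section $x\in X(K)$ and a section $y:C\to X_K$. Suppose also that $y^{-1}(x)$ is a Cartier divisor of degree $\mu$, and put $e=\deg y^*H$.

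By (\ref{section}), the two sections have classes $H-g$ and $H-g+y^*H$. Hence $a=2g-y^*H$ on $C$. Restricting the first class to the second section gives $\mu=e-\deg g$. It follows that
\begin{equation}\label{degree}
\deg (g+a)_{|C}=2e-3\mu.
\end{equation}

\subsection{Generation modulo linear sections}

\begin{lemma}\label{two}
We have $2\,\CH_i(X)\subset R_i$.
\end{lemma}

\begin{proof}
Every $i$-cycle supported on $l_0$ lies in $\im P_*$. Let $\Sigma\not\subset l_0$ be a subvariety of dimension $i$, and let $T$ be the closure of the graph of $\Sigma\times l_0\dashrightarrow X^{[2]}$. The divisor $D$ is the sum of two sections, which map to $\Sigma$ and to $l_0$ respectively. The generic fibre of $T\to\Sigma$ is $l_0\otimes k(\Sigma)$, on which $e=1$ and $\mu=0$. By (\ref{degree}), the class in Proposition \ref{residual} is $2[\Sigma]$ plus a cycle supported on $l_0$.
\end{proof}

\begin{lemma}\label{odd}
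If $\Sigma\subset X$ is a geometrically reduced subvariety of dimension $i$, then $[\Sigma]\in R_i$.
\end{lemma}

\begin{proof}
A separating transcendence basis of $K=k(\Sigma)$ provides a dense open subset $U\subset\Sigma$ and a smooth morphism $\phi:U\to\mathbb A^{i-1}$ of relative dimension $1$. The relative Hilbert scheme $T^0=\mathrm{Hilb}^2(U/\mathbb A^{i-1})$ is closed in $U^{[2]}$ and smooth of pure dimension $i+1$. Its universal subscheme is $D^0=U\times_{\mathbb A^{i-1}}U$, which maps to $X$ by the first projection.

Let $T$ be the reduced closure of $T^0$ in $\Sigma^{[2]}$. Since $D\to T$ is finite and flat, $D^0$ is dense in $D$. Since $q(D)\subset\Sigma$, the class in Proposition \ref{residual} is $N[\Sigma]$, where $N$ is the degree of $g+a$ on the generic fibre $C$ of $D\to\Sigma$.

Over the projective $K$-curve $C$, the family of subschemes contains the constant section given by the generic point $x\in\Sigma(K)$. It is therefore of the form $x+y$. At a point of $y^{-1}(x)$ the subscheme is supported in $U$, so this point belongs to $C\cap D^0$. Now $C\cap D^0$ is the fibre of $\phi_K$ through $x$, which is a smooth curve, and on it $y$ is the inclusion. Thus $y^{-1}(x)$ is one reduced $K$-point.

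By (\ref{degree}), $N=2e-3$ is odd. We conclude by Lemma \ref{two}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA} (i)]
If $k$ is perfect, this is Lemma \ref{odd}.

Suppose that $k$ has odd characteristic, and let $\Sigma$ be a subvariety of dimension $i$. Choose a finite purely inseparable extension $k'$ such that $(\Sigma_{k'})_{red}$ is geometrically reduced. Applying Lemma \ref{odd} over $k'$ and pushing forward, we find that an odd multiple of $[\Sigma]$ lies in $R_i$. By Lemma \ref{two}, so does $[\Sigma]$.

Suppose that $k$ has characteristic $2$. Let $K/k$ be finitely generated of transcendence degree $i$. For $x\in X(K)$, let $\langle x\rangle\in\CH_i(X)$ be the push-forward of the fundamental class of a projective model of $K$ on which $x$ is a morphism. We must show that $\langle x\rangle\in R_i$. If $K/k$ is separable, so are its subextensions, and Lemma \ref{odd} applies. In general $K$ is obtained from a separable extension of $k$ by a tower of quadratic extensions. So we may assume the assertion for a subfield $K'$ with $[K:K']=2$.

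If $x$ comes from $x'\in X(K')$, then $\langle x\rangle=2\langle x'\rangle$. Otherwise $x$ is a closed point of degree $2$ of $X_{K'}$, and spans a line $l$ over $K'$. Choose a projective model $T$ of $K'$ on which $l$ defines a morphism to $G$. If $l\subset X_{K'}$, then $\langle x\rangle\in q_*\CH_i(P_T)\subset R_i$. If not, $l\cap X_{K'}=x+z$ with $z\in X(K')$. The divisor of $q^*f$ on $P_T$ then consists of the closures of $x$ and $z$, together with families of lines of $X$. Hence $\langle x\rangle+\langle z\rangle\in R_i$, and $\langle z\rangle\in R_i$ by assumption.
\end{proof}

\subsection{The class of a linear section}

We use localized top Chern classes \cite[\S14.1]{Fu} in the following way. Let $s$ be a section of a vector bundle $\mathcal E$, and let $\mathcal E'$ be a subbundle. Let $\omega\in\CH_*(W)$ be the localized class of the induced section of $\mathcal E/\mathcal E'$, whose zero scheme is $W$. Then the localized class of $s$ maps to $c_{top}(\mathcal E')\cap\omega$ in $\CH_*(W)$.

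\begin{proof}[Proof of Theorem \ref{thmA} (ii)]
Put $c=n-i$. By (i), it suffices to prove that $9H_X^c$ and $5H_X^c$ belong to $\im P_*$.

Let $\gamma\in\CH_{2n-4}(F(X))$ be the localized class of the section $f$ of $\mathrm{Sym}^3S^\vee$ on $G$. On $P_G$ this bundle has the quotient $\OO(3)$, in which $f$ cuts out $q^{-1}(X)$. So the image of $p^*\gamma$ in $\CH_*(q^{-1}(X))$ is
$$(2H+\zeta)(H+2\zeta)\,3\zeta=6\zeta^3+15H\zeta^2+6H^2\zeta.$$
The map $q$ is the projective bundle $P(V/\OO(-1))\to\PP^{n+1}$, with relative hyperplane class $\zeta$. Thus $q_*\zeta^n=1$, $q_*\zeta^{n+1}=-H$, and $q_*\zeta^m=0$ for all other $m$. It follows that
$$q_*(\zeta^mp^*\gamma)=0\ \text{ for } m\leq n-4,\qquad q_*(\zeta^{n-2}p^*\gamma)=9H_X,\qquad q_*(\zeta^{n-1}p^*\gamma)=-9H_X^2.$$
Symmetric polynomials in $H$ and $\zeta$ come from $G$. We multiply $\gamma$ by
$$\zeta^{n-2}H^{c-1}+H^{n-2}\zeta^{c-1},\qquad \zeta^{n-1}H^{n-4}+H^{n-1}\zeta^{n-4},\qquad (\zeta H)^{n-2}$$
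in the respective cases $c\leq n-3$, $c=n-2$ (where $n\geq4$) and $c=n-1$. Applying $P_*$ gives $\pm9H_X^c$.

Now let $T$ be the variety of pairs $(y,l)$, where $y\in l_0$ and $l$ is a line of $\PP^{n+1}$ through $y$. Put $h=y^*H$ and $\eta=g-h$. Then $h^2=0$, $\deg\eta^nh=1$ and $\deg\eta^{n+1}=-1$. On $P_T$, the section $y$ has class $H-\eta$ by (\ref{section}). Dividing $q^*f$ by its equation gives a section of $\mathrm{Sym}^2S^\vee\otimes\OO(\eta)$ on $T$, whose zero scheme maps to $F(X)$. Let $\gamma'$ be its localized class, and put
$$\theta=(H+\zeta+\eta)(2\zeta+\eta)=(2\eta+h)(3\eta+2h-2H).$$
By the property recalled above and the additivity of pseudo-divisors, $q_*p^*(\eta^{c-1}\gamma')$ differs from $X\cdot q_*(\theta\eta^{c-1})$ by a cycle supported on $l_0$. So the class $X\cdot q_*(\theta\eta^{c-1})$ belongs to $\im P_*$. Finally, $p_*H^{m+1}=\eta^m+h\eta^{m-1}$ for $m\geq1$, and hence
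$$\deg(\theta\eta^{c-1}H^{i+1})=\deg\big(\eta^{c-1}(2\eta+h)(\eta^{i+1}+3h\eta^i)\big)=-2+7=5.$$
The class in question is therefore $5H_X^c$.
\end{proof}

\begin{remark}\label{sharp}
(a) Let $X$ be a smooth complex cubic of dimension $n\geq3$. For $\gamma\in\CH_{n-1}(F(X))$ we have $P_*\gamma=(\gamma\cdot p_*q^*[x])[X]$. The lines through an Eckardt point $x$ of the Fermat cubic form a cubic hypersurface $Y\subset P(T_xX)$ with excess bundle $\OO(2)$, so that $q^*[x]=2\zeta\cap[Y]$. By deformation, $p_*q^*[x]$ is divisible by $2$ in $H_{2n-6}(F(X),\ZZ)$ for every smooth $X$. Thus $P_*$ is never onto $\CH_n(X)$.

(b) For a very general complex cubic threefold, $F(X)$ has Picard number $1$, and the curve $C_l$ of lines meeting a line $l$ satisfies $C_l^2=5$ \cite[Chapter 5]{Hu}. So $C_l$ generates the divisors modulo numerical equivalence, and $P_*\gamma\cdot l=\gamma\cdot C_l$ is always divisible by $5$. Thus $H_X\notin\im P_*$.

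(c) For the generic cubic, over the function field of the parameter space, (ii) already fails for $i=1$. This observation of Benoist is recorded in the introduction of \cite{Sh2}.
\end{remark}

\section{Triviality of $\CH_i$ in large dimension}

In this section $k$ is algebraically closed of characteristic $\neq2$ and $X$ is smooth. We use the Tsen--Lang theorem \cite{La}: over a field of transcendence degree $d$ over $k$, any $r$ quadratic forms in more than $2^dr$ variables have a common nontrivial zero. The first lemma iterates Mboro's argument with osculating lines.

\begin{lemma}\label{three}
If $n\geq2^i+9$, then $3^{i+2}\,\CH_i(X)\subset\ZZ\cdot H_X^{n-i}$.
\end{lemma}

\begin{proof}
Put $C_r=\im P_{r*}+H\cdot\CH_{i+1}(X)\subset\CH_i(X)$. Then $C_0=\CH_i(X)$, and $3C_{i+1}=3H\cdot\CH_{i+1}(X)\subset\ZZ\cdot H_X^{n-i}$. It suffices to show that $3C_r\subset C_{r+1}$ for $0\leq r\leq i$.

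Let $T\subset F_r(X)$ be a subvariety of dimension $i-r$, and let $\Lambda\subset V\otimes k(T)$ be the subspace given by its generic point. For $\lambda\in\Lambda$ and $v$ in a complement of $\Lambda$, write
$$f(\lambda+tv)=tf_1(\lambda,v)+t^2f_2(\lambda,v)+t^3f(v).$$
The identical vanishing in $\lambda$ of $f_1$ and $f_2$ imposes $\binom{r+2}2$ linear and $r+1$ quadratic conditions on the $n+1-r$ coordinates of $v$. We have
$$(r+1)2^{i-r}+\binom{r+2}2+r\ \leq\ 2^i-2^r+\binom{r+2}2+2r+1\ \leq\ 2^i+9\ \leq\ n.$$
So there is a nonzero solution $v$.

After replacing $T$ by a birational projective model, the family $P$ of $r$-planes becomes a subbundle of a family $P'$ of $(r+1)$-planes, generically spanned by $\Lambda$ and $v$. If $f(v)=0$, then $P'$ maps to $X$, and the class of $P$ in $P'$ is $H$ plus a pull-back from $T$. Hence $P_{r*}[T]\in C_{r+1}$. If $f(v)\neq0$, the divisor of $f$ on $P'$ is $3P$ plus families of $(r+1)$-planes of $X$. Its image lies in $\ZZ\cdot H_X^{n-i}\subset C_{r+1}$, so that $3P_{r*}[T]\in C_{r+1}$.
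\end{proof}

The second lemma is the projection argument of \cite[Lemma 4.2.4]{Pa}, with $2$ inverted.

\begin{lemma}\label{twoprim}
If $n\geq2i+(i+2)(2i+3)/3$, then $X$ contains an $i$-plane $\Lambda$ such that $H_X^{n-i}=3[\Lambda]$ and $\CH_i(X)/\ZZ[\Lambda]$ is a $2$-primary torsion group.
\end{lemma}

\begin{proof}
A cubic $n$-fold contains an $r$-plane as soon as $(r+1)(n+1-r)\geq\binom{r+3}3$ \cite[Th\'eor\`eme 2.1]{DM}. So $X$ contains a maximal linear subspace $\Pi$ of dimension $r\geq2i+1$. Let $\Lambda\subset\Pi$ be an $i$-plane.

By maximality, no $\PP^{r+1}\supset\Pi$ lies in $X$. As $\Pi$ is a hyperplane of such a $\PP^{r+1}$, the class $H_X^{n-i}=H^{r-i}\cap[X\cap\PP^{r+1}]$ comes from $\CH_i(\Pi)$. It has degree $3$, so it equals $3[\Lambda]$.

The blow-up $\widetilde X$ of $X$ along $\Pi$ is a family of $r$-dimensional quadrics over $\PP^{n-r}$, on which the exceptional divisor $E$ induces the hyperplane class. Let $Q$ be the fibre over any scheme point, and let $a\leq i<r/2$. After an extension of degree a power of $2$, the quadric $Q$ is a cone over a split smooth quadric, and $\CH_a(Q)$ is generated by a linear subspace. By transfer, $\CH_a(Q)[\frac12]$ is generated by $E^{r-a}\cap[Q]$ over the original field.

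Consequently, a subvariety of dimension $i$ of $\widetilde X$ with image $B\subset\PP^{n-r}$ is equivalent, with $2$ inverted, to a cycle on $E$ plus a cycle lying over a proper closed subset of $B$. By induction on $\dim B$, the map $\CH_i(E)[\frac12]\to\CH_i(\widetilde X)[\frac12]$ is onto. Hence so is $\CH_i(\Pi)[\frac12]\to\CH_i(X)[\frac12]$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propC}]
We have $2^i+14\geq2i+(i+2)(2i+3)/3$ for all $i$, so both lemmas apply. The group $\CH_i(X)/\ZZ[\Lambda]$ is $2$-primary and is killed by $3^{i+2}$, hence it is zero.
\end{proof}

\section{Cubics with nontrivial Griffiths group}

\subsection{Degeneration to a family of quadric cones}

Let $A=\CC[s_1^{\pm1},\dots,s_j^{\pm1}]$. A \emph{monomial} is a Laurent monomial with coefficient $1$. Its \emph{parity} is its exponent vector modulo $2$. A diagonal quadratic form over $\CC(s_1,\dots,s_j)$ whose coefficients are monomials of distinct parities is anisotropic. Indeed, when it is evaluated on polynomials, the lexicographically leading monomials of its terms have distinct parities and cannot cancel.

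Our starting point is the identity $u(x-m)^2=ux^2-2(um)x+um^2$. Its right-hand side is a cubic as soon as $u$, $um$ and $um^2$ are expressed by forms of degrees $1$, $2$, $3$ in coordinates already at hand. The following definition keeps track of these conditions.

\begin{definition}
A \emph{list} is a finite sequence of elements of $A$, its \emph{entries}, obtained from $1,s_1,\dots,s_j$ by steps of the two types below. Here $L$ is the linear span of the entries present before the step, and $L^d$ is the span of the products of $d$ elements of $L$.
\begin{itemize}
\item[(M)] Choose a monomial entry $u$, and append an element $m$ with $um\in L^2$.
\item[(S)] Choose monomial entries $u_1,\dots,u_r$, called \emph{pivots}, and append $m_1,\dots,m_r$ with
$$u_am_a\in L^2\ \text{ for all }a,\qquad\sum_au_am_a^2\in L^3.$$
In this case we write $u_a\to m_a$.
\end{itemize}
The list is \emph{admissible} if the pivots of all its steps (S), counted with repetitions, have distinct parities. The arrows then divide the entries into disjoint \emph{paths}, possibly reduced to one entry. A path is \emph{odd} if it contains an odd number of nonzero entries.
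\end{definition}

Entries are distinguished by their position in the list. The step $u\to0$ always satisfies the conditions in (S).

\begin{proposition}\label{degen}
Consider an admissible list in $j$ variables, with $N$ entries and $w\geq1$ steps (M). Assume that
\begin{equation}\label{zeros}
\#\{\text{zero entries}\}\ \geq\ w+\#\{\text{odd paths}\}.
\end{equation}
Put $i=j+w$ and $n=N+w-2$. Then there are a smooth complex cubic $n$-fold $X$ and a surjective homomorphism $\nu:\CH_i(X)\to\ZZ/2$ with $\nu(H_X^{n-i})=0$. If the entries span a vector space of dimension $>i+1$, then $\nu$ vanishes on all $i$-planes of $X$.
\end{proposition}

\begin{proof}
Note that $N\geq1+j+2w$, so that $n>i$. On $\PP^{n+1}$ we take one coordinate $x_m$ for each entry $m$, and a further coordinate $\ell_m$ for each entry appended by a step (M). Let $Z$ be the closure of the set of points with $x_m=m(s)$, where $s\in\mathbb G_m^j$ and the $\ell_m$ are arbitrary. It has dimension $i$.

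Number the steps $b=1,\dots,B$. For each appended entry $m$, let $u_m$ be the monomial entry chosen with it. Choose a quadratic form $A_m$, in the coordinates of the entries preceding the step, which represents $u_mm$. For a step $b$ of type (S), choose likewise a cubic form $C_b$ which represents $\sum u_mm^2$. According to the type of the step, put
$$f_b=\ell_m(x_{u_m}x_m-A_m)\qquad\text{or}\qquad f_b=\sum_m(x_{u_m}x_m^2-2A_mx_m)+C_b,$$
the sum being over the entries appended in that step. These cubics vanish on $Z$.

\emph{Step 1: a smooth cubic containing $Z$.}
Along each path, group the nonzero entries in consecutive pairs. One entry is left over in each odd path. By (\ref{zeros}), the coordinates of these leftover entries and the $w$ coordinates $\ell_m$ can be paired with coordinates of distinct zero entries. Let $f_0$ be the sum of $x^2x'+xx'^2$ over all pairs of coordinates $\{x,x'\}$, and of the cubes of the coordinates of the remaining zero entries. This cubic is smooth.

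Give weight $3^b$ to $x_m$ if $m$ is appended in step $b$, and weight $0$ to all other coordinates. The quadric $x_{u_m}x_m-A_m$ vanishes on $Z$, and $x_{u_m}x_m$ is its unique term of highest weight. The coordinate of a zero entry also vanishes on $Z$. So each monomial $\mu$ of $f_0$ is the unique term of highest weight of a cubic $g_\mu$ vanishing on $Z$.

After the substitution $x\mapsto c^{\mathrm{wt}(x)}x$, the cubic $\sum_\mu c^{-\mathrm{wt}(\mu)}g_\mu$ tends to $f_0$ as $c\to\infty$. For large $c$ it is therefore a smooth cubic $f_\infty$ containing $Z$.

\emph{Step 2: the degeneration.}
Put $r_b=3^{B-b}$, and let $\Omega$ be the field of complex Puiseux series in $\tau$. Let $X\subset\PP^{n+1}_\Omega$ be defined by
$$f=\sum_b\tau^{-2r_b}f_b+\tau^df_\infty.$$
Since $f_\infty$ is smooth, only finitely many values of its coefficient give a singular cubic. So $X$ is smooth for a suitable $d\geq1$. It contains $Z_\Omega$. As $\Omega$ is abstractly isomorphic to $\CC$, it suffices to construct $\nu$ for this $X$.

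Let $U\subset X$ be the open subset where the coordinates of $1,s_1,\dots,s_j$ are nonzero. On $U$ we set these coordinates equal to $1,s_1,\dots,s_j$. For $m$ appended in step $b$ we substitute
\begin{equation}\label{subst}
x_m=m(s)+\tau^{r_b}y_m,\qquad\ell_m=\tau^{r_b}\lambda_m.
\end{equation}
Every entry $m'$ preceding step $b$ satisfies $x_{m'}\equiv m'(s)$ modulo $\tau^{3r_b}$. According to the type of the step, we thus have
$$f_b\equiv\tau^{2r_b}u_m\lambda_my_m\qquad\text{or}\qquad f_b\equiv\sum_mu_m(x_m-m)^2=\tau^{2r_b}\sum_mu_my_m^2\pmod{\tau^{3r_b}}.$$
Hence $f$ becomes an element of $A[\tau,y,\lambda]$ whose reduction modulo $\tau$ is
$$\varphi=\sum_{\mathrm{(M)}}u_m\lambda_my_m+\sum_{\mathrm{(S)}}u_my_m^2.$$
We obtain a flat model $\mathcal U$ of $U$ over $\CC[[\tau]]$, with special fibre $U_0=\{\varphi=0\}$.

\emph{Step 3: the invariant.}
Let $K=\CC(s_1,\dots,s_j)$ and let $Q$ be the projective quadric of $\varphi$ over $K$. The generic fibre of $U_0\to\mathbb G_m^j$ is the affine cone $\widehat Q$. We compose restriction to $U$, specialization, and restriction to the punctured generic fibre:
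$$\CH_i(X)\to\CH_i(U)\to\CH_i(U_0)\to\CH_w(\widehat Q\setminus\{0\})=\CH_{w-1}(Q)/H\cdot\CH_w(Q).$$
The specialization map \cite[\S20.3]{Fu} takes a subvariety to the special fibre of its closure. It does not require properness, and it is compatible with the extensions $\CC[[\tau^{1/r}]]$. The last equality is \cite[Example 2.6.3]{Fu}.

We claim that every $w$-dimensional subvariety of $Q$ has even degree. Adjoin to $K$ an indeterminate $t_m$ for each step (M), and consider the linear subspace of codimension $w$ defined by $\lambda_m=t_my_m$. On this subspace $\varphi$ is diagonal, with monomial coefficients of distinct parities, so it is anisotropic. By Springer's theorem \cite[VII.2.7]{Lam}, it remains anisotropic over every extension of odd degree. Thus every $0$-cycle on the corresponding quadric has even degree. Intersecting a $w$-dimensional subvariety with the subspace gives such a $0$-cycle, of the same degree. This proves the claim.

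We can therefore define $\nu$ as the above composition followed by the degree modulo $2$. The variety $Z$ is given in $U$ by $y=0$. Its image is the class of a linear subspace $\PP^{w-1}\subset Q$, so $\nu(Z)=1$. Since $\OO(1)$ is trivial on $U$, we have $\nu(H_X^{n-i})=0$.

Finally, let $\Lambda\subset X$ be an $i$-plane with $\nu(\Lambda)\neq0$. The closure of $\Lambda\cap U$ meets $U_0$ above the generic point of $\mathbb G_m^j$. The formulas (\ref{subst}) define a morphism $\mathcal U\to\PP^{n+1}$, given on $U_0$ by $x_m=m(s)$ and $\ell_m=0$. So the limit of $\Lambda$ in $\PP^{n+1}_\CC$, which is an $i$-plane, contains this point for generic $s$. This forces the span of the entries to have dimension at most $i+1$.
\end{proof}

\begin{corollary}\label{griff}
In the situation of Proposition \ref{degen}, if $2i<n$, then $\Griff_i(X)\neq0$.
\end{corollary}

\begin{proof}
The class $3[Z]-\deg(Z)H_X^{n-i}$ has degree $0$, so it is homologically trivial by the Lefschetz theorem. Its image under $\nu$ is nonzero. The group of algebraically trivial classes is divisible, being generated by images of Jacobians, so $\nu$ vanishes on it.
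\end{proof}

\begin{example}\label{ex25}
Take four variables $a,b,c,d$, and append $ab$, $cd$, $abcd$ by steps (M). Then perform the steps
$$d\to abc,\quad c\to abd,\quad b\to acd,\quad a\to bcd,\quad abd\to ac\to bd,\quad abc\to ad\to bc.$$
In each of them $um$ is $abcd$ or $a\cdot abcd$. Up to symmetry, the conditions on $um^2$ are
$$d(abc)^2=abcd\cdot ab\cdot c,\qquad abd(ac)^2=a\cdot abc\cdot acd,\qquad ac(bd)^2=abcd\cdot b\cdot d.$$
We now have the sixteen squarefree monomials. Perform $u\to0$ for the eight which are not yet pivots. There are four odd paths, starting at $1,ab,cd,abcd$, so (\ref{zeros}) holds. Here $j=4$, $w=3$ and $N=24$. We obtain a smooth cubic of dimension $25$ with $\Griff_7(X)\neq0$. The variety $Z$ is a cone, with vertex a plane, over the Segre variety $(\PP^1)^4$.
\end{example}

\subsection{Long lists}

An admissible list has at most $2^j$ pivots, and each step (M) increases $i$ by one. For Theorem \ref{thmB} we need lists of length close to $2^j$, on a logarithmic scale, with few steps (M). We treat the variables in groups of $e$, using only two steps (M) for each group.

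\begin{proposition}\label{long}
Fix $e\geq2$. For every $R\geq1$ there are integers $i_0=(e+13)R+O(1)$ and $0\leq n_0=O(R)$ with the following property. For all $i\geq i_0$ and $1\leq\ell\leq2^{eR}$, there is an admissible list satisfying (\ref{zeros}) with
$$j+w=i,\qquad N+w-2=n_0+2(i-i_0)+\ell,\qquad1\leq w=O(R),$$
whose entries span a space of dimension $\geq j+\ell$. The implied constants depend only on $e$.
\end{proposition}

\begin{proof}
All variables are entries from the start, and we name them as they are needed. Indices $k,l$ run from $1$ to $e$. Put $\sigma=e^2+6e$.

\emph{Step 1: preparation.}
Take auxiliary variables $t$, $a_k$, $a'_k$, $c_k$, $d_k$, $o_1,\dots,o_\sigma$, and $6\sigma$ further auxiliary variables, called \emph{letters}. A monomial in the auxiliary variables will be called a \emph{constant}. By steps (M), multiplying or dividing by one variable at a time, append all constants with exponents in $[-6,6]$. This takes $O(1)$ steps.

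A \emph{stock} is a set of $\sigma$ monomial entries $u$, not yet used as pivots, each given with a constant $\delta$ such that $u\delta$ is an entry. We require $\delta$ to have nonzero parity, to have exponents in $[-2,2]$, and to involve no letter. The first stock is $\{o_1,\dots,o_\sigma\}$, with $\delta=t$.

\emph{Step 2: the rounds.}
We perform $R$ rounds. Each has its own variables $z,s_1,\dots,s_e$, uses the current stock as pivots, and creates a new stock. It begins by appending $z^{-1}$ by a step (M). From then on, for constants $\gamma,\gamma'$ with exponents in $[-2,2]$, the steps
\begin{equation}\label{reflect}
\gamma z^{\pm1}\to\gamma'z^{\mp1}
\end{equation}
satisfy (S), because $\gamma\gamma'$, $\gamma\gamma'^2$ and $z^{\mp1}$ are entries.

(a) We first produce the $\sigma$ \emph{targets}
$$za_k,\quad za_kc_k,\quad za_kc_k^2,\quad za'_k,\quad za'_kd_k,\quad za'_kd_k^2/c_k,\quad zc_k/d_l.$$
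Match them bijectively with the stock. To each element $u$ of the stock assign three letters $b,b',b''$ of its own and an element $y\in\{z,z^{-1}\}$, specified below.

Using (\ref{reflect}), append along a single path starting at $z$ the $3\sigma$ monomials
\begin{equation}\label{helpers}
yb/\delta,\qquad ybb',\qquad yb/(b'\delta).
\end{equation}
When two consecutive terms have the same exponent of $z$, insert between them the opposite power of $z$ multiplied by a letter not otherwise used in the round.

The step $u\to yb$ is now allowed, since
$$u\cdot yb=(u\delta)(yb/\delta),\qquad u(yb)^2=(u\delta)(ybb')\big(yb/(b'\delta)\big).$$
Let $z\gamma$ be the target of $u$. We continue by $yb\to z\gamma$ if $y=z^{-1}$, and by $yb\to b''/z\to z\gamma$ if $y=z$. These two routes differ in length by one. We choose $y$ so that the whole path ending at $z\gamma$ has an even number of entries.

(b) Perform $za_k\to c_ks_k$ and then $za'_k\to d_ks_k$. The products $um$ are $(za_kc_k)s_k$ and $(za'_kd_k)s_k$. The products $um^2$ are $(za_kc_k^2)s_k^2$ and $(za'_kd_k^2/c_k)(c_ks_k)s_k$. Next, by a step (M) with $u=z$, append
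$$\Theta=\sum_kc_ks_k^2/z.$$

(c) For each $l$, perform one step (S) with the $e$ pivots $u_{kl}=zc_k/d_l$, appending the elements $m_{kl}=d_ls_ks_l/z$. This is allowed because
$$u_{kl}m_{kl}=(c_ks_k)s_l,\qquad\sum_ku_{kl}m_{kl}^2=\Theta\cdot(d_ls_l)\cdot s_l.$$

(d) Perform $m_{ll}\to c_l/(d_ls_l)\to ts_l$. In the first step, $um=(c_ls_l)z^{-1}$ and $um^2=(c_l^2/d_l)z^{-1}$. In the second, $um=tc_l/d_l$ and $um^2=(t^2c_l/d_l)s_l$.

The new stock consists of the $7e+e(e-1)=\sigma$ entries
$$za_kc_k,\quad za'_kd_k,\quad za'_kd_k^2/c_k,\quad c_ks_k,\quad d_ks_k,\quad ts_k,\quad s_k,\quad m_{kl}\ (k\neq l).$$
The first six types have the form $\gamma z$ or $\gamma s_k$, and we take $\delta=1/\gamma$. For $s_k$ we take $\delta=t$. For $m_{kl}$ we take $\delta=d_k/d_l$, so that $m_{kl}\delta=m_{lk}$.

Let us check the parities. Apart from the old stock, the pivots of the round which involve no letter have the parities of
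$$z,\quad za_k,\quad za'_k,\quad zc_kd_l,\quad zd_l,\quad c_ld_ls_l.$$
These differ from one another and from those of the new stock, which are also pairwise distinct. The remaining pivots contain a letter to an odd power. They are distinguished by their letters, except that the pairs $yb$, $yb/\delta$ and $ybb'$, $yb/(b'\delta)$ are distinguished by $\delta$. Finally, all these parities involve a variable of the present round and no variable of another round. So the list remains admissible.

The entries of the round which are neither pivots nor in the new stock are $z^{-1}$, $\Theta$, the last of the monomials (\ref{helpers}), and the $za_kc_k^2$. The paths ending at the $za_kc_k^2$ are not odd, by the choice made in (a). So each round terminates at most three odd paths.

\emph{Step 3: a long path.}
We now have $eR$ variables $s$ for which $ts$ and $\gamma_s/s$ are entries, where $\gamma_s$ is one of the constants $c_l/d_l$. Take a new variable $v$ and append $v^{-1}$ by a step (M). A Hamiltonian path in the cube $(\ZZ/2)^{eR}$ gives monomials $v=v_0,v_1,\dots,v_{2^{eR}-1}$ of distinct parities, each obtained from the preceding one by multiplying by one of the variables $s$. We form the path
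$$v_0\to t/v_0\to v_1\to t/v_1\to v_2\to\cdots$$
and stop it when it has $\ell$ entries.

In the first step $um=t$ and $um^2=t^2\cdot v^{-1}$. Let $v_{r+1}=sv_r$. For the step $t/v_r\to v_{r+1}$ we have
$$um=ts,\qquad um^2=(ts)\cdot s\cdot v_r.$$
For the step $v_{r+1}\to t/v_{r+1}$ we have
$$um=t,\qquad um^2=(t/v_r)\cdot(\gamma_s/s)\cdot(t/\gamma_s).$$
The entries of this path have distinct parities, all involving $v$. So the list is still admissible.

\emph{Step 4: the zero entries.}
So far we have used $(e+1)R+O(1)$ variables and $2R+O(1)$ steps (M). There are $\ell+O(R)$ entries and at most $3R+O(1)$ odd paths. Choose $\kappa=5R+O(1)$, independent of $\ell$, bounding the right-hand side of (\ref{zeros}).

Repeat $\kappa$ times the following operation. Take a new variable $x$, append $t/x$ by a step (M), and form the paths
$$x\to c_1/x\to0,\qquad t/x\to d_1x\to0.$$
In the two steps with $m\neq0$, the products $um$ are constants, and the products $um^2$ are $(c_1^2/t)(t/x)$ and $(td_1^2)x$. The four pivots have distinct parities, all involving $x$. Each operation adds two zero entries, one step (M) and no odd path. So (\ref{zeros}) now holds.

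At this point $j+w$ is an integer $i_0=(e+13)R+O(1)$, and $N+w-2=n_0+\ell$ with $0\leq n_0=O(R)$. Both $i_0$ and $n_0$ are independent of $\ell$.

Lastly, take $i-i_0$ new variables $x$, each with a step $x\to0$. Each of them increases $j$ by $1$ and $N$ by $2$, and preserves (\ref{zeros}). The entry $1$, the $j$ variables and the $\ell-1$ further entries of the long path are distinct monomials, which gives the bound on the span.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Fix $e\geq2$ with $e>13/\varepsilon$, and put $R=\lceil(\log_2n)/e\rceil$. For $n$ large,
$$i_0\leq(1+13/e)\log_2n+O(1)\leq i.$$
The integer $\ell=n-n_0-2(i-i_0)$ satisfies
$$2\varepsilon n-O(\log n)\leq\ell\leq n\leq2^{eR}.$$
So Proposition \ref{long} provides a list with the given values of $n$ and $i$. Since $w=O(\log n)$, its entries span a space of dimension at least $j+\ell>j+w+1=i+1$.

By Proposition \ref{degen}, there is a smooth cubic $n$-fold $X$ for which $\CH_i(X)$ is not generated by $H_X^{n-i}$ and the $i$-planes. By Corollary \ref{griff}, $\Griff_i(X)\neq0$. If $n\geq2i+(i+2)(2i+3)/3$, Lemma \ref{twoprim} shows that the classes of degree $0$ are $2$-primary torsion. In that case $\Griff_i(X)$ contains an element of order $2$.
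\end{proof}

\end{document}
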